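\documentclass[aps,pre,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1.} }{\hfill$\square$\par\medskip}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Overlapping Clusters and the Largest Clique Problem:\\
Beyond Every Power-Law Tradeoff}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let an arbitrary graph on $N$ vertices contain a clique of size $N/k$. For all
fixed $k$ and $s$, and every sufficiently large constant $r$, we find a clique
of size $N/r$ deterministically in time $O(2^{N/r^{s}})$. The same time
suffices to color a $k$-colorable graph with $r$ colors, where the best power
known, even for $k=3$, was $s=3$.
\end{abstract}

\maketitle

\section{Introduction}

Put weights on the missing edges of a graph $G$ and let a density diffuse along
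them. If the diffusion has few slow modes, a search over these modes exposes a
region that is poor in clique vertices and can be discarded. If it has many,
part of the density stays trapped in small clusters, each of which can be
searched separately. Different weights produce different, overlapping clusters.
This paper shows that their solutions can be combined at a very small cost.

Gudkov, Nussinov and Nussinov~\cite{gnn} searched for cliques through another
kind of cluster formation, in which the vertices move under attractive and
repulsive forces. They recovered planted cliques in test graphs with up to 400
vertices, including dense backgrounds and overlapping cliques, but proved no
guarantee. Their main example has a clique on a quarter of the vertices. We ask
what can be guaranteed for \emph{every} graph with $N$ vertices and a clique of
size $N/k$, where $k$ is fixed.

Fast algorithms recover only a vanishing part of such a clique. Alon and
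Kahale~\cite{ak}, building on Ref.~\cite{kms}, find about $N^{3/(k+1)}$
vertices when the clique density exceeds $1/k$ by a constant. For general
graphs, Feige's approximation ratio $O(N(\log\log N)^2/\log^3N)$~\cite{feige}
was recently improved by Lovett~\cite{lovett} to
$N/2^{\Omega((\log N)^{1/3})}$ in quasi-polynomial time. The related problem of
coloring a 3-colorable graph can now be solved with $O(N^{0.1537})$ colors in
polynomial time~\cite{dkyy}. Recovering any constant fraction $1/r$ of the
vertices is NP-hard already for $k=3$, according to a recent
preprint~\cite{openai}. One therefore asks how fast the exponent of the running
time can fall as $r$ grows.

The known answers are power laws. Without a promise on the clique size, Bansal
\emph{et al.}~\cite{bclnn} obtain the approximation ratio $r$ with an exponent
of roughly $N/(r\log^2r)$. Under the Exponential Time Hypothesis (ETH) the
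exponent must then be at least $N^{1-o(1)}/r^{1+o(1)}$~\cite{cln}. For coloring
3-colorable graphs with $O(r)$ colors, Atserias and Dalmau~\cite{ad} reached
the exponent $N/r^2$ and Guruswami and Jain~\cite{gj} reached $N/r^3$, both up
to logarithmic factors. The latter method combines branching with semidefinite
rounding, and the power it gives tends to one as $k$ grows. Here we obtain every
power, for every $k$.

\begin{theorem}\label{thm}
Fix a positive integer $k$ and numbers $\eps,\beta\in(0,1)$. There are a
constant $c$ and a deterministic algorithm with the following property. Given
$T$ with $N^\beta\le T\le N$, and a graph on $N$ vertices that has a clique of
size at least $N/k$, it finds in time $O(2^T)$ a clique of size at least
\begin{equation}\label{main}
\frac{N}{c\,(N/T)^{\eps}} .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Fix positive integers $k,s$ and $\beta\in(0,1)$. There is $r_0$ such that,
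whenever $r\ge r_0$ and $r^s\le N^{1-\beta}$, time $O(2^{N/r^s})$ suffices
(i) to find a clique of size at least $N/r$ in a graph that has one of size at
least $N/k$, and (ii) to color a $k$-colorable graph with at most $r$ colors.
\end{corollary}

The loss in Eq.~(\ref{main}) depends on $N/T$ alone. It contains no factor
growing with $N$, not even a logarithm, and this is what allows $r$ to be a
constant. At the other end of the range, $T=N^\beta$ gives a clique of size
$\Omega(N^{1-\eps})$.

The alternative between few slow modes and small clusters is due to Arora,
Barak and Steurer~\cite{abs} and, for small eigenvalues, to
Steurer~\cite{steurer}. The search over modes follows Refs.~\cite{kolla,abs}.
Arora and Ge~\cite{ag} applied related ideas to coloring special classes of
graphs. Discarding poor regions is a device of Refs.~\cite{bh,feige}. The main
new ingredient is the treatment of the overlaps, Lemma~\ref{cover} below.

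The dormitory example of Ref.~\cite{gnn}, in which one must select mutually
compatible students, shows why overlaps are the difficulty. Suppose that every
conflict is between classmates or between teammates. We can make a selection
within each class and within each team, and then admit the students who were
selected twice. Each such system of groups costs a constant factor, so we can
afford only a few systems. Diffusion, however, hands us many, and tells us only
that each conflict lies within a group in a fixed fraction of them. We shall
see that after a mild thinning of the applicants, a bounded number of systems
accounts for every remaining conflict.

\section{Searching for Cliques in Arbitrary Graphs}

Let $H$ be the complement of $G$, so that the cliques of $G$ are the
independent sets of $H$. All edges below are edges of $H$. Put
\begin{equation}
\Delta=N/T .
\end{equation}
The parts of a vertex partition are called \emph{cells}, and a partition
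\emph{captures} an edge if both ends lie in one cell. The norm $\|\cdot\|$ is
Euclidean. Implicit constants may depend on the fixed parameters, which we take
to be rational, but never on $N$ or $T$.

We begin with a single cluster. The following is a version of the results in
Refs.~\cite{abs,steurer}. We include the proof because the cluster size has to
be bounded in terms of $\Delta$ alone. Write $M(C)=\sum_{u,v\in C}M_{uv}$.

\begin{lemma}\label{cluster}
Fix $\lambda,\gamma\in(0,1)$. There is $\delta_1>0$ such that the following
holds for all sufficiently large $\Delta$. Let $M$ be a symmetric nonnegative
matrix of order at most $N$, with row sums at most $1$, that has more than $T$
eigenvalues of modulus at least $\lambda$. Then one can find in polynomial time
a nonempty set $C$ with $|C|\le\Delta^{1+2\gamma}$ and $M(C)\ge\delta_1|C|$.
\end{lemma}

\begin{pf}
Let $j$ be the least integer with $\lambda^{2j}\le\Delta^{-\gamma}$, and put
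$\rho=\lambda^{2+2/\gamma}$. Since $\mathrm{tr}\,M^{2j}\ge T\lambda^{2j}$,
there is a coordinate vector $e_v$ for which the vectors $a_i=M^ie_v$ satisfy
\begin{equation}
\|a_j\|^2\ge\lambda^{2j}/\Delta\ge
\max\{\rho^{\,j},\ \lambda^2\Delta^{-1-\gamma}\}.
\end{equation}
Each $a_i$ is nonnegative with $\|a_i\|_1\le1$, and $\|a_i\|$ does not increase
with $i$. For some $i<j$ we have $\|a_{i+1}\|^2\ge\rho\|a_i\|^2$. The vector
$z=(a_i+a_{i+1})/\|a_i\|$ then obeys
\begin{equation}
z^{\top}Mz\ge2\rho,\qquad \|z\|^2\le4,\qquad
\|z\|_1^2\le4\Delta^{1+\gamma}/\lambda^2 .
\end{equation}
Let $C_t=\{u:z_u^2>t\}$. Because
$\sum_{u,v}M_{uv}\max(z_u,z_v)^2\le2\|z\|^2\le8$, the Cauchy--Schwarz
inequality gives
\begin{equation}
\int_0^\infty M(C_t)\,dt=\sum_{u,v}M_{uv}\min(z_u,z_v)^2
\ge\frac{(z^{\top}Mz)^2}{8}\ge\frac{\rho^2}{2}.
\end{equation}
Define $t_0$ by $\sqrt{t_0}\,\|z\|_1=\rho^2/4$. As $M(C_t)\le|C_t|$, the range
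$t<t_0$ contributes at most $\sum_u\min(z_u^2,t_0)\le\rho^2/4$ to the integral.
Also $\int_0^\infty|C_t|\,dt\le4$. Hence some nonempty $C_t$ with $t\ge t_0$
has $M(C_t)\ge\delta_1|C_t|$, where $\delta_1=\rho^2/16$. Its size is at most
$\|z\|_1/\sqrt{t_0}\le16\Delta^{1+\gamma}/(\lambda\rho)^2$, which is at most
$\Delta^{1+2\gamma}$ for large $\Delta$. We find it by trying all $v$, all
$i<j$ and all level sets.
\end{pf}

Next we apply this to the whole graph. Either a poor region can be guessed, or
small cells capture every edge with a fixed frequency.

\begin{lemma}\label{alt}
Fix $k$ and $\gamma\in(0,1)$. There are $\sigma,\delta\in(0,1)$ such that, for
all sufficiently large $\Delta$ and any vertex set $U$, one of the following
can be produced in time $2^{O(T)}N^{O(1)}$.
\begin{itemize}
\item[(a)] A list of $2^{O(T)}$ subsets of $U$, each of size at least
$\sigma N$, such that for every independent set $I$ some listed set $Z$ has
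$|Z\cap I|\le|Z|/(2k)$.
\item[(b)] A set $U'\subseteq U$ with $|U\setminus U'|\le3N/(8k)$, and
partitions $P_1,\dots,P_L$ of $U'$, where $2\le L=O(\log\Delta)$. All cells
have size at most $S=\lfloor\Delta^{1+2\gamma}\rfloor$, and every edge within
$U'$ is captured by at least $\delta L$ of the partitions.
\end{itemize}
\end{lemma}

\begin{pf}
Set
\begin{equation}
\xi=\frac1{8k},\qquad\sigma=\xi^3,\qquad\lambda=\sigma^2,\qquad
\delta=\frac{\delta_1\lambda^2}{8},
\end{equation}
with $\delta_1$ from Lemma~\ref{cluster}. Let $\mathcal F$ be the polytope of
nonnegative weights $x$ on the edges within $U$ that have weight at most $1$ at
each vertex and total weight at least $\xi N$. If $\mathcal F$ is empty, a
maximal matching has fewer than $\xi N$ edges. Deleting its endpoints leaves no
edges, and (b) holds with singleton cells. Assume that $\mathcal F$ is
nonempty.

\emph{One choice of weights.} We show that each $x\in\mathcal F$ yields either
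(a), or a partition with cells of size at most $S$ that captures weight at
least $4\delta N$. Let $M$ be the symmetric matrix of the weights $x$. Remove
clusters one at a time by Lemma~\ref{cluster}, as long as the remaining
principal submatrix has more than $T$ eigenvalues of modulus at least
$\lambda$. Let $X$ be the union of the clusters. If $|X|\ge\lambda^2N$, the
clusters, completed by singletons, capture weight at least
$\delta_1|X|/2\ge4\delta N$.

Otherwise, obtain $M'$ from $M$ by setting the rows and columns in $X$ to zero.
Its eigenvectors with eigenvalues of modulus at least $\lambda$ span a space
$W$ of dimension at most $T$. Construct a $\lambda\sqrt N$-net, with $2^{O(T)}$
points, of the ball of radius $\sqrt N$ in $W$~\cite{fn1}. Let $d_v$ be the row
sums of $M$. Our list consists of those sets among
\begin{equation}
Z_*=\{v:d_v\ge\xi\},\qquad Z_\psi=\{v:\psi_v\ge\sigma\}
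\quad(\psi\text{ in the net})
\end{equation}
that have at least $\sigma N$ elements. Since $\sum_vd_v\ge2\xi N$ and
$d_v\le1$, we have $|Z_*|\ge\xi N$, so $Z_*$ is listed.

Let $I$ be independent and suppose that $|Z_*\cap I|>|Z_*|/(2k)$. Let $f$ be
the indicator of $I\cap U$, and put $\phi=Mf$. This vector vanishes on $I$, has
entries in $[0,1]$, and satisfies
\begin{equation}
\sum_v\phi_v=\sum_{v\in I\cap U}d_v\ge\frac{\xi^2N}{2k}=4\sigma N .
\end{equation}
So at least $2\sigma N$ of its entries are at least $2\sigma$. Treating the
deleted rows and columns separately gives
$\|(M-M')f\|\le2\sqrt{|X|}\le2\lambda\sqrt N$. The vector $M'f$ is within
$\lambda\sqrt N$ of its projection on $W$, which has norm at most $\sqrt N$.
Hence $\|\phi-\psi\|\le4\lambda\sqrt N$ for some $\psi$ in the net. The number
of vertices with $|\phi_v-\psi_v|\ge\sigma$ is then at most
$16\lambda^2N/\sigma^2\le\sigma N/(2k)$. It follows that $|Z_\psi|\ge\sigma N$
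and $|Z_\psi\cap I|\le\sigma N/(2k)$, which proves (a).

\emph{Varying the weights.} We now use the standard ``regularized leader''
update of online optimization~\cite{online}. For a vector $y$ indexed by the
edges, let
\begin{equation}\label{pot}
\Phi(y)=\min_{x\in\mathcal F}
\Big[\langle y,x\rangle+\frac{N}{2\delta}\|x\|^2\Big].
\end{equation}
Start from $y=0$ and repeat the following $n=\lceil N/\delta^2\rceil$ times.
Apply the preceding step to the minimizer $x$ in Eq.~(\ref{pot}), and stop if
it gives (a). Otherwise add to $y$ the indicator $p$ of the captured edges. By
strong convexity, the bracket evaluated at any $x'\in\mathcal F$ is at least
$\Phi(y)+(N/2\delta)\|x'-x\|^2$. Therefore
\begin{equation}
\Phi(y+p)\ge\Phi(y)+\langle p,x\rangle-\frac{\delta}{2N}\|p\|^2
\ge\Phi(y)+3\delta N .
\end{equation}
We have $\Phi(0)\ge0$, and $\|x\|^2\le N/2$ on $\mathcal F$. So the final $y$
satisfies
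\begin{equation}
\langle y,x\rangle\ge3\delta nN-\frac{N^2}{4\delta}\ge2\delta nN
\qquad\text{for all }x\in\mathcal F .
\end{equation}
A matching made of edges with $y_e<2\delta n$ thus cannot belong to
$\mathcal F$, and so has fewer than $\xi N$ edges. Delete the endpoints of a
maximal such matching. This removes at most $N/(4k)$ vertices.

Every remaining edge is captured by at least a fraction $2\delta$ of the $n$
partitions. Each partition captures at most $NS/2$ edges, so at most
$NS/(4\delta)$ edges remain. Sample
$L=\lceil(4/\delta)\ln(2kS/\delta)\rceil$ of the partitions independently. By
Chernoff's bound, a given edge is captured fewer than $\delta L$ times with
probability at most $e^{-\delta L/4}$. The expected number of such edges is at
most $N/(8k)$, and the method of conditional expectations finds a sample with
no more than that. Deleting one end of each of them gives (b).
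\end{pf}

We turn to the overlaps. Using all $L$ partitions, at a constant cost each,
would lose a large power of $\Delta$. Suppose instead that we keep $q$ of them,
and that the neighbors of each vertex are covered by $K$ cells from each kept
partition. Random thinning can then remove the uncaptured edges at a cost of
about $K^q$. Thus $\log K$ must be a small multiple of $(\log\Delta)/q$. This
is the reason for the factor $1/q$ in the next lemma.

\begin{lemma}\label{cover}
For all $\delta,\theta\in(0,1)$ there is an integer $b$ with the following
property. Let $\Omega$ be a finite nonempty set and let $h:2^\Omega\to[0,1]$ be
nondecreasing. Write $h(i|B)=h(B\cup\{i\})-h(B)$, and call $A\subseteq\Omega$
large if $|A|\ge\delta|\Omega|$. Then there is a sequence $R\in\Omega^q$, with
$1\le q\le b$, such that every large $A$ contains a set $B$ with $|B|\le b$ and
\begin{equation}\label{pred}
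h(i|B)\le\theta/q\qquad\text{for some entry $i$ of $R$.}
\end{equation}
\end{lemma}

\begin{pf}
Put $\alpha=\delta^2/4$. Choose $\eta\in(0,1/2)$ with
$\eta+H_2(\eta)\le\alpha/2$, where $H_2$ is the binary entropy, and put
$\kappa=\eta\theta$. Say that $R\in\Omega^q$ \emph{fails over} $(B_0,b)$ if
there is a large $A\supseteq B_0$, called a witness, such that
$h(i|B)>\theta/q$ for every entry $i$ of $R$ and every $B$ with
$B_0\subseteq B\subseteq A$ and $|B\setminus B_0|\le b$. We prove the following
by induction on $m\ge0$.

\emph{Claim.} For all $\tau>0$ and integers $q_0\ge1$ there are an integer $b$
and a probability distribution $\pi$ on $\{q_0,\dots,b\}$, not depending on
$\Omega$, $h$ or $B_0$, with this property. If $h(B_0)>1-m\kappa$, the length
$q$ is drawn from $\pi$, and $R$ is uniform in $\Omega^q$, then $R$ fails over
$(B_0,b)$ with probability at most $\tau$.

The lemma is the case $m>1/\kappa$, $B_0=\emptyset$, $\tau=1/2$. For $m=0$ the
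claim is vacuous. For $m\ge1$, put $w=\lceil2/\delta\rceil$ and
$J=\lceil2w/\tau\rceil$, and increase $q_0$ until
\begin{equation}\label{q0}
J^2e^{-\alpha q_0/4}+J\,2^{-\alpha q_0/2}\le\tau/4 .
\end{equation}
For $j=1,\dots,J$ in turn, take $(b_j,\pi_j)$ from the claim for $m-1$, with
this $q_0$ and with error
\begin{equation}
\tau_j=\frac{\tau}{4J^2}\,2^{-(b_1+\dots+b_{j-1})} .
\end{equation}
Let $b=b_1+\dots+b_J$, and let $\pi$ be the average of the $\pi_j$.

Fix $B_0$ with $h(B_0)>1-m\kappa$. Independently for each $j$, draw $q_j$ from
$\pi_j$ and then two independent uniform sequences $R_j,R_j'\in\Omega^{q_j}$.
If $R_j$ fails over $(B_0,b)$, let $A_j$ be a witness, chosen as a function of
$R_j$ alone. Otherwise let $A_j=\emptyset$. A \emph{$j$-extension} is a set
obtained by adding some entries of $R_j'$ to $B_0$. Consider three events, in
which entries are counted with multiplicity.
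\begin{itemize}
\item[(E1)] For all $j<j'$ and every $j$-extension $B$ with
$h(B)\ge h(B_0)+\kappa$, the sequence $R_{j'}$ does not fail over $(B,b_{j'})$.
\item[(E2)] For all $j<j'$ with $|A_j\cap A_{j'}|\ge2\alpha|\Omega|$, at least
$\alpha q_j$ entries of $R_j'$ lie in $A_j\cap A_{j'}$.
\item[(E3)] For all $j$ and every $j$-extension $B$ by at most $\eta q_j$
entries, if $F_B=\{i:h(i|B)\le\theta/q_j\}$ contains no entry of $R_j$, then it
contains fewer than $\alpha q_j$ entries of $R_j'$.
\end{itemize}

There are at most $2^{b_j}$ $j$-extensions, and they are independent of
$R_{j'}$. By induction, (E1) is violated with probability at most
$\sum_{j<j'}2^{b_j}\tau_{j'}\le\tau/4$. Conditioning on $R_1,\dots,R_J$ and
using Chernoff's bound shows that (E2) is violated with probability at most
$J^2e^{-\alpha q_0/4}$.

For (E3) we use the two-sample and compression arguments of learning
theory~\cite{vc}. Fix $j$, $q=q_j$, and the set $D$ of positions whose entries
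are added. There are at most $2^{H_2(\eta)q}$ choices of $D$. Condition on the
entries of $R_j'$ in $D$, which determine $F_B$. At every other position,
condition on the unordered pair formed by the entries of $R_j$ and $R_j'$. A
violation requires at least $(\alpha-\eta)q$ of these pairs to have exactly one
member in $F_B$, and each such member to fall in $R_j'$. This has probability
at most $2^{-(\alpha-\eta)q}$. So (E3) is violated with probability at most
$J2^{-\alpha q_0/2}$. By Eq.~(\ref{q0}), all three events hold with probability
at least $1-\tau/2$.

Suppose that they hold and that $w$ of the $R_j$ fail over $(B_0,b)$. Let
$\mu\ge w\delta\ge2$ be the sum of the densities of their $w$ witnesses. By
Cauchy--Schwarz, the densities of the intersections, summed over ordered pairs
of distinct indices, total at least $\mu^2-\mu\ge w^2\delta^2/2$. Hence
$|A_j\cap A_{j'}|\ge2\alpha|\Omega|$ for some $j<j'$.

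Starting from $B=B_0$, we grow a $j$-extension inside $A_j\cap A_{j'}$. Since
$A_j$ is a witness, $F_B$ contains no entry of $R_j$. As long as at most
$\eta q_j$ entries have been added, (E2) and (E3) therefore supply an entry of
$R_j'$ in $(A_j\cap A_{j'})\setminus F_B$. Adding it raises $h$ by more than
$\theta/q_j$. After $\lceil\eta q_j\rceil$ steps we have
\begin{equation}
h(B)\ge h(B_0)+\kappa,\qquad B\subseteq A_{j'},\qquad
|B\setminus B_0|\le b_j .
\end{equation}
Because $b_j+b_{j'}\le b$, the set $A_{j'}$ is also a witness that $R_{j'}$
fails over $(B,b_{j'})$. This contradicts (E1).

The expected fraction of the $R_j$ that fail over $(B_0,b)$ is thus at most
$w/J+\tau/2\le\tau$. This fraction is the failure probability under $\pi$, and
the claim follows.
\end{pf}

We can now assemble the search. When $\Delta$ is a constant, the cells have
constant size and can be searched exhaustively. An induction on the cell size
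covers the other values of $\Delta$.

\begin{pf}[Proof of Theorem~\ref{thm}]
We prove the following by induction on the integer $\ell\ge2$, for all $k$ and
$\eps$. On inputs with $N\le T^{\ell/2}$, an algorithm with running time
$2^{O(T)}$ always returns an independent set. If $H$ has an independent set $I$
with $|I|\ge N/k$, the returned set has size
$\Omega(N/\max(1,\Delta)^\eps)$. On these inputs, factors polynomial in $N$ are
absorbed in $2^{O(T)}$.

If $\Delta$ is below any given constant, exhaustive search suffices. This
settles $\ell=2$. Let $\ell\ge3$, let $\Delta$ be large, and take
$\gamma=1/(2\ell)$. Since $\Delta^{1/\ell}\le T^{1/2}$, the cell size in
Lemma~\ref{alt} satisfies
\begin{equation}\label{size}
S\le\Delta^2,\qquad S\le N/T^{1/2}\le T^{(\ell-1)/2}.
\end{equation}

\emph{Discarding poor regions.} Apply Lemma~\ref{alt}, starting with $U$ equal
to the whole vertex set. In case (a), branch over the listed sets $Z$ and
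continue with $U\setminus Z$. Every branch reaches case (b) after at most
$1/\sigma$ deletions, so there are $2^{O(T)}$ branches. On some branch, all the
deleted sets satisfy $|Z\cap I|\le|Z|/(2k)$. They are disjoint, so this branch
ends with
\begin{equation}\label{left}
|U'\cap I|\ge\frac Nk-\frac N{2k}-\frac{3N}{8k}=\frac N{8k}.
\end{equation}

\emph{Choosing a few partitions.} For $v\in U'$ and nonempty
$B\subseteq\Omega=\{1,\dots,L\}$, let $C_B(v)$ be the intersection of the cells
containing $v$ in the partitions $P_i$, $i\in B$. Define
\begin{equation}
h_v(\emptyset)=0,\qquad h_v(B)=1-\frac{\ln|C_B(v)|}{2\ln S}\in[1/2,1].
\end{equation}
Lemma~\ref{cover}, with $\theta=\eps/12$, gives a constant $b$ and a sequence
$R(v)$ for each $v$. Exhaustive search finds $R(v)$ in polynomial time, because
$2^L=\Delta^{O(1)}$. The set $B$ in Eq.~(\ref{pred}) is nonempty, because
$\theta<1/2$.

Group the vertices by their sequence $R(v)$, into at most $L^{b+1}$ classes.
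The classes in which $I$ has density below $1/(16k)$ together contain at most
$N/(16k)$ vertices of $I$. By Eq.~(\ref{left}), some class $Y$ satisfies
\begin{equation}\label{class}
|Y\cap I|\ge\frac{|Y|}{16k},\qquad|Y\cap I|\ge\frac{N}{16kL^{b+1}} .
\end{equation}
The algorithm performs the remaining steps for every class on every branch, and
returns the largest result. We follow this class $Y$. Let $R$ be its sequence,
$q$ the length of $R$, and $K=S^{2\theta/q}$. By Eq.~(\ref{size}),
\begin{equation}\label{Kq}
K^q\le\Delta^{\eps/3}.
\end{equation}

\emph{Searching the cells.} Let $C$ be the intersection of $Y$ with a cell of
$P_i$, $i\in R$. By Eq.~(\ref{size}), the algorithm for $\ell-1$ applies to
every subset of $C$. We use it with $k'=32kb$ and $\eps'=\eps/(3b)$. If a
subset has an independent set of density at least $1/k'$, the algorithm returns
one of density at least $1/g$, where $g=O(\Delta^{\eps'})$. Run it
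$\chi=\lceil k'g\rceil$ times, each time on the uncolored part of $C$, and give
a new color to the set returned.

At most $|C|/k'$ vertices of $I\cap C$ stay uncolored. Otherwise each run would
have colored more than $|C|/(k'g)$ vertices, and so more than $|C|$ in total.
Summing over the cells and over $i\in R$, at most $b|Y|/k'\le|Y\cap I|/2$
vertices of $Y\cap I$ lack a color in one of these partitions. Group the
vertices that have all their colors by their tuple of colors, and let $Y'$ be
the largest group. Then
\begin{equation}\label{Yp}
|Y'|\ge\frac{|Y\cap I|}{2\chi^b},\qquad\chi^b=O(\Delta^{\eps/3}),
\end{equation}
and no partition $P_i$ with $i\in R$ captures an edge within $Y'$.

\emph{Thinning.} For $u\in Y'$ and $i\in R$, let $\Lambda_i(u)$ be the set of
cells $C$ of $P_i$ such that
\begin{equation}
|C\cap C_B(u)|\ge|C_B(u)|/K
\quad\text{for some $B$ with $1\le|B|\le b$.}
\end{equation}
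Each $B$ contributes at most $K$ cells, so
$|\Lambda_i(u)|\le Q:=\lfloor K\rfloor L^{b+1}$. For each distinct $i\in R$,
mark every cell of $P_i$ independently with probability $1/(2Q)$. Keep $u$ if,
for every $i\in R$, its own cell is marked and no other cell in $\Lambda_i(u)$
is marked. This happens with probability at least $(4Q)^{-q}$. The method of
conditional expectations finds a marking that keeps at least $|Y'|/(4Q)^q$
vertices.

The kept vertices form an independent set. Indeed, suppose that both ends of an
edge $uv$ are kept. The set $A$ of indices of the partitions that capture $uv$
has size at least $\delta L$. Since $R=R(v)$, Eq.~(\ref{pred}) gives an index
$i\in R$ and a nonempty $B\subseteq A$, with $|B|\le b$, such that
\begin{equation}
|C_{B\cup\{i\}}(v)|\ge|C_B(v)|/K .
\end{equation}
Now $C_B(v)=C_B(u)$, because $B\subseteq A$. So the cell of $v$ in $P_i$
belongs to $\Lambda_i(u)$. That cell is marked and $u$ is kept, so it is the
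cell of $u$. Thus $P_i$ captures $uv$, which is impossible within $Y'$. This
argument does not involve $I$, so the output is independent for every class and
every input.

By Eqs.~(\ref{class})--(\ref{Yp}) and $L=O(\log\Delta)$, the number of kept
vertices is at least
\begin{equation}
\frac{N}{32k\,4^b\,L^{(b+1)^2}\,\chi^b\,K^q}=\Omega(N/\Delta^\eps).
\end{equation}
Each of the $2^{O(T)}$ branches makes polynomially many recursive calls, so the
total time is $2^{O(T)}$. This completes the induction.

Finally, take $\ell=\lceil4/\beta\rceil$ and write the time bound as $2^{aT}$
with $a\ge1$. Run the algorithm with $\lceil T/a\rceil$ in place of $T$. This
is allowed for all large $N$, since then $(N^\beta/a)^{\ell/2}\ge N$. Smaller
graphs are searched exhaustively. The time becomes $O(2^T)$, and the size
guarantee changes by a constant factor.
\end{pf}

\begin{pf}[Proof of Corollary~\ref{cor}]
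Take $\eps=1/(2s)$. For (i), put $T=N/r^s$. The loss in Eq.~(\ref{main}) is
$c\sqrt r$, which is at most $r$ once $r\ge c^2$.

For (ii), put $T=N/(2kr^s)$, which is at least $N^{\beta/2}$ if $r_0$ is large.
Every induced subgraph has an independent set of density at least $1/k$. While
more than $T$ vertices are uncolored, Theorem~\ref{thm} (with $\beta/2$,
applied to the complement) gives a new color class containing a fraction
$\Omega(r^{-1/2})$ of them. After $O(\sqrt r\log r)$ rounds at most $T$
vertices remain, and we color these exhaustively with $k$ more colors. For
large $r_0$ this uses at most $r$ colors. The time is
$2^{kT}N^{O(1)}=O(2^{N/r^s})$.
\end{pf}

The theorem also limits how compact the worst-case instances can be. Bansal
\emph{et al.}~\cite{bclnn} observed that such algorithms bound the size of
hardness reductions from below. With a clique of fixed density, as in
Ref.~\cite{openai}, the size must grow faster than every power of the gap.

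\begin{corollary}
Assume ETH, and fix $k$ and $s$. For all sufficiently large $r$, no
polynomial-time reduction maps 3-SAT formulas with $m$ clauses to graphs with
$N\le r^sm$ vertices, in such a way that satisfiable formulas give a clique of
size at least $N/k$ and unsatisfiable ones give no clique of size at least
$N/r$.
\end{corollary}

\begin{pf}
Apply Corollary~\ref{cor}(i) with $s+1$ and $\beta=1/2$, searching exhaustively
if $N<r^{2s+2}$. Such a reduction would then decide 3-SAT in time
$2^{m/r}m^{O(1)}$. By the sparsification lemma~\cite{ipz}, ETH excludes this
for large $r$.
\end{pf}

These results are asymptotic. The constant $b$ in Lemma~\ref{cover} comes from
a nested recursion and is enormous, so nothing practical follows for a
dormitory with 400 applicants. For the same reason we have kept $k$ fixed. The
algorithm returns a large clique, which need not be the largest. The condition
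$T\ge N^\beta$ is used to bound the depth of the recursion, and the proof does
not decide whether Eq.~(\ref{main}) can be reached in polynomial time.

\begin{thebibliography}{99}
\bibitem{fn1} If $W=\{0\}$, the net is $\{0\}$. Otherwise take a cubic lattice
in $W$ with spacing $\lambda\sqrt{N/\dim W}$, and keep its points of norm at
most $2\sqrt N$. A volume comparison bounds their number by
$(O(1/\lambda))^{\dim W}$. The covering radius is $\lambda\sqrt N/2$, which
leaves room for computing a basis of $W$ to polynomially many digits. The
minimizers in Eq.~(\ref{pot}) solve convex quadratic programs with rational
data of polynomial length. They, and the eigenvalue counts, can be computed
exactly in polynomial time.
\end{thebibliography}

\end{document}
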